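\documentclass[a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\sech}{sech}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[P\'olya's conjecture for the third and fourth eigenvalues]{P\'olya's conjecture for the third and fourth Dirichlet eigenvalues of planar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's inequality $|\Om|\la_k(\Om)\ge 4\pi k$ for $k=3$ and $k=4$ and for every planar open set of finite area. In this generality it was known for $k=1,2$. For the third eigenvalue we set an explicit stability estimate for the Faber-Krahn inequality against a competing potential energy. For the fourth one we combine a surgery of nodal domains with the Borsuk-Ulam theorem.
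\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Foreword}
Let $\Om\subset\R^2$ be a nonempty open set of finite area $|\Om|$, and let $\la_1(\Om)\le\la_2(\Om)\le\dots$ be the eigenvalues of its Dirichlet Laplacian, repeated according to multiplicity. By Weyl's law, $|\Om|\la_k(\Om)\sim4\pi k$ as $k\to\infty$. In 1954 P\'olya \cite{po54} conjectured that the asymptotic expression is a lower bound for each eigenvalue:
\begin{equation}\label{eq:polya}
|\Om|\,\la_k(\Om)\ge 4\pi k,\qquad k=1,2,\dots
\end{equation}
Two cases follow from symmetrization. Let $j=2.404825\ldots$ be the first positive zero of the Bessel function $J_0$, and set
\[
\Lambda:=\pi j^2=18.1684\ldots
\]
The \emph{Faber-Krahn} and \emph{Hong-Krahn-Szeg\H{o}} inequalities (see \cite{he}) read
\begin{equation}\label{eq:classical}
|\Om|\,\la_1(\Om)\ge\Lambda,\qquad |\Om|\,\la_2(\Om)\ge2\Lambda,
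\end{equation}
with equality for one disk and for two equal disjoint disks, respectively. They give \eqref{eq:polya} for $k=1,2$, but not for $k=3$, because $2\Lambda\approx36.34$ and $12\pi\approx37.70$. This paper is about the next two cases.

\subsection*{Motivation and background}
Most of the progress on \eqref{eq:polya} concerns special shapes. P\'olya \cite{po61} proved it for domains which tile the plane, and Filonov, Levitin, Polterovich and Sher \cite{flps} proved it for the disk. For arbitrary sets, the inequalities of Berezin \cite{be} and Li and Yau \cite{ly} give $|\Om|\la_k(\Om)\ge2\pi k$, which for $k=3,4$ is weaker than the bound inherited from $\la_2$. Freitas \cite{fr} observed that in higher dimension the analogues of \eqref{eq:classical} cover further eigenvalues. In the plane, as far as we know, $k=3$ has remained the first open case, and $2\Lambda$ is the best explicit lower bound on record for both $|\Om|\la_3$ and $|\Om|\la_4$.

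The difficulty is that the optimal shapes are unknown. It is conjectured that $|\Om|\la_3$ is minimized by a disk, with value about $46.12$, and $|\Om|\la_4$ by two unequal disks, with value about $64.29$. Wolf and Keller \cite{wk} studied the local minimality of the disk, and Dai and Zhao \cite{dz} have recently proved quantitative local minimality of both candidates under smooth perturbations. These results do not cover sets far from the candidates.

Another line of research concerns the stability of \eqref{eq:classical}. We refer to \cite{fmp,bdv} for the first inequality, to \cite{gmr} for a version with a computable constant, and to \cite{bp,zz} for the second inequality. Mazzoleni and Ruffini \cite{mr} used stability to control a competing term. They proved that, for $\alpha\in(1,N)$ and small $\eps>0$, the ball $B$ minimizes $\la_1+\eps V_\alpha$ among subsets of $\R^N$ of unit measure, although it \emph{maximizes} the Riesz energy $V_\alpha(G)=\int_G\int_G|z-z'|^{\alpha-N}\,dz\,dz'$. Equivalently,
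\begin{equation}\label{eq:mr}
V_\alpha(G)\ge V_\alpha(B)-\eps^{-1}\big(\la_1(G)-\la_1(B)\big),\qquad |G|=|B|=1.
\end{equation}
Thus a small Faber-Krahn deficit gives a lower bound for an energy which rearrangement bounds from above. Our starting point is to use this competition on several disjoint pieces of one set, so that the two bounds become incompatible.

\subsection{Main results}
We settle the cases $k=3$ and $k=4$ of the conjecture, with no assumption of boundedness, regularity or connectedness.

\begin{theorem}\label{thm:main}
Every nonempty open set $\Om\subset\R^2$ of finite area satisfies
\[
|\Om|\,\la_k(\Om)>4\pi k\qquad\text{for }k=1,2,3,4.
\]
\end{theorem}

The new cases come from two stronger estimates, valid for the same class of sets.

\begin{theorem}\label{thm:three}
We have $|\Om|\,\la_3(\Om)\ge 77/2$.
\end{theorem}

\begin{theorem}\label{thm:four}
We have $|\Om|\,\la_4(\Om)\ge 3\Lambda=54.505\ldots$
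\end{theorem}

\begin{remark}
Theorem \ref{thm:four} continues the list \eqref{eq:classical}: it says that $\la_4(\Om)$ is at least the first eigenvalue of a disk of area $|\Om|/3$. Since $3\Lambda>16\pi$, it also improves on the bound $2\pi k$ for $5\le k\le 8$. We do not prove \eqref{eq:polya} for any $k\ge5$, and our constants are smaller than the conjectured minima recalled above.
\end{remark}

\subsection{Outline of the proof and structure of the paper}
Theorems \ref{thm:three} and \ref{thm:four} have independent proofs, both by contradiction.

{\bf Strategy of the proof of Theorem \ref{thm:three}.}
We slide a horizontal line across $\Om$ until each side carries two disjointly supported test functions with Rayleigh quotient essentially at most $\la_3(\Om)$. No condition is imposed on the line. Reflecting the four supports produces four sets, and if $|\Om|\la_3(\Om)<77/2$ all of them have a small Faber-Krahn deficit. An estimate in the spirit of \eqref{eq:mr} then shows that $\Om$ has a large energy in a potential concentrated along the line. The same holds for a vertical line. By rearrangement, a set of the given area cannot be so concentrated along both lines.

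For this argument the constants have to be numerical, which is not the case in \cite{mr}. We therefore replace the Riesz energy by $\int_G\sech^2y\,dx\,dy$ and prove the estimate directly. This weight is the area element of the sphere in Mercator coordinates, and it also makes the rearrangement bound exactly computable. Reflections of nearly optimal sets are used in \cite{fmp}, and comparisons with spherical caps through conformal metrics are classical, see \cite{ban}.

{\bf The surgery argument.}
If $|\Om|\la_4(\Om)<3\Lambda$, there is room for only two nodal domains of low energy. We would like to assign a direction, pointing from the negative domain to the positive one, in a continuous way. This would contradict the Borsuk-Ulam theorem. The direction is ambiguous when one domain surrounds the other, so we cut the surrounding domain at the first level at which all its rings open. Below that level the superlevel sets have a large perimeter. This surplus forces one component to keep more than half of the remaining area, and we follow that component.

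Unlike the surgery of tails in \cite{mr}, our cut is made along level lines. The use of planarity to bound the dimension of a space of functions with few nodal domains goes back to Cheng \cite{ch}, and a Borsuk-type argument of this kind for graphs appears in \cite{ls}.

\medskip
{\bf Plan of the paper.}
Section \ref{sec:setting} collects the classical tools and the upper bound for the competing energy. The lower bound is obtained in Section \ref{sec:stability}, and the two are compared in Section \ref{sec:three}. Section \ref{sec:surgery} contains the surgery, and Section \ref{sec:four} completes the proofs of Theorems \ref{thm:four} and \ref{thm:main}.

\section{Setting, notations and some preliminary results}\label{sec:setting}
Points of the plane are denoted by $z=(x,y)$, and integrals without a domain are taken over $\R^2$. We write $u_\pm=\max\{\pm u,0\}$, and $P(A)$ for the perimeter of $A$. Functions in $H^1_0$ of an open set are extended by zero. The symbol $|\cdot|$ is also used for the area on the unit sphere $\Sp^2$.

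\subsection{Eigenvalues and quadratic forms}
The products $|\Om|\la_k(\Om)$ are invariant under rigid motions and dilations. For $\la>0$ set
\[
Q_\la(u):=\int\big(|\nabla u|^2-\la u^2\big),\qquad u\in H^1(\R^2).
\]
We have $Q_\la(u)=Q_\la(u_+)+Q_\la(u_-)$, and both terms are continuous on $H^1(\R^2)$. Approximating the first $k$ eigenfunctions in $H^1$ by test functions, we get
\begin{equation}\label{eq:space}
\la_k(\Om)<\la\quad\Longrightarrow\quad Q_\la\text{ is negative definite on a $k$-dimensional space }E\subset C_c^\infty(\Om).
\end{equation}

\subsection{Some facts on symmetrization}
For $w\ge0$, let $w^*$ be the radially nonincreasing function whose superlevel sets have the same areas as those of $w$. The P\'olya-Szeg\H{o} inequality states that $\int|\nabla w^*|^2\le\int|\nabla w|^2$ for $w\in H^1$. It holds in the plane and, with caps in place of disks, on $\Sp^2$, see \cite{sp,bae}. In the plane it gives the functional form of the Faber-Krahn inequality: if $v\in H^1(\R^2)$ and $|\{v\ne0\}|<\infty$, then
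\begin{equation}\label{eq:fk}
|\{v\neq0\}|\int|\nabla v|^2\ge\Lambda\int v^2.
\end{equation}
We also need the two formulas behind its usual proof, see \cite{ta,cf}. If $w\ge0$ is Lipschitz with compact support in $\R^2$ and $\mu(s)=|\{w>s\}|$, then
\[
\int|\nabla w|^2\ge\int_0^{\max w}\frac{P(\{w>s\})^2}{-\mu'(s)}\,ds,\qquad
\int|\nabla w^*|^2=\int_0^{\max w}\frac{4\pi\mu(s)}{-\mu'(s)}\,ds.
\]
In particular,
\begin{equation}\label{eq:double}
P(\{w>s\})^2\ge8\pi\mu(s)\ \text{ for a.e. }s>0\quad\Longrightarrow\quad\int|\nabla w|^2\ge2\int|\nabla w^*|^2.
\end{equation}

\subsection{The competing energy}
For a measurable set $A\subset\R^2$ we define
\[
V(A):=\int_A\sech^2y\,dx\,dy,\qquad V^\perp(A):=\int_A\sech^2x\,dx\,dy.
\]
Each of these can be arbitrarily close to $|A|$, but not for the same set.

\begin{lemma}\label{le:upper}
If $|A|=4\pi t$ with $0<t<\pi/4$, then
\[
V(A)+V^\perp(A)\le\frac{8\pi\tan t}{1+\tan t}.
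\]
\end{lemma}

\begin{proof}
Let $F=\sech^2x+\sech^2y$. Among sets of given area, the integral of $F$ is largest on a superlevel set of $F$ with that area. To compute it, write $(\tanh x,\tanh y)=(\xi,\eta)=(\rho\cos\phi,\rho\sin\phi)$. Then $F=2-\rho^2$ and
\[
dx\,dy=\frac{d\xi\,d\eta}{(1-\xi^2)(1-\eta^2)}
=\left(\frac1{1-\rho^2\cos^2\phi}+\frac1{1-\rho^2\sin^2\phi}\right)\frac{\rho\,d\rho\,d\phi}{2-\rho^2}.
\]
For $\rho<1$, the integral of the bracket over $\phi\in(0,2\pi)$ is $4\pi/\sqrt{1-\rho^2}$. The substitution $s=\sqrt{1-\rho^2}$ gives, for $0<\sigma<1$,
\[
|\{F>1+\sigma^2\}|=4\pi\int_\sigma^1\frac{ds}{1+s^2}=4\pi\Big(\frac\pi4-\arctan\sigma\Big),\qquad
\int_{\{F>1+\sigma^2\}}F=4\pi(1-\sigma).
\]
It remains to choose $\sigma=\tan(\frac\pi4-t)=(1-\tan t)/(1+\tan t)$.
\end{proof}

\section{A stability estimate with explicit constants}\label{sec:stability}
Our aim here is to bound $V$ from below in terms of the Faber-Krahn deficit. We start with a numerical form of the Faber-Krahn inequality on the sphere. The comparison between a cap and a disk used in its proof is known, see \cite{bag}.

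\begin{lemma}\label{le:sphere}
Let $\nu\ge6$, and let $U\in H^1(\Sp^2)$ be nonzero and satisfy $\int_{\Sp^2}|\nabla U|^2\le\nu\int_{\Sp^2}U^2$. Then
\[
|\{U\ne0\}|\ge\frac{\Lambda}{\nu+7/8}.
\]
\end{lemma}

\begin{proof}
Let $\theta\in(0,\pi]$ be the geodesic radius of a cap of area $|\{U\neq0\}|=4\pi\sin^2(\theta/2)$. We use the bounds $\sin1>0.84$ and $\sin\frac12>0.4794$. If $\theta>1$, the area exceeds $2.88$, while $\Lambda/(6+7/8)<2.65$. So we may suppose that $\theta\le1$.

By symmetrization of $|U|$, the number $\nu$ is at least the infimum of
\[
\frac{\int_0^\theta\varphi'(r)^2\sin r\,dr}{\int_0^\theta\varphi(r)^2\sin r\,dr}
\]
over radial profiles vanishing at $\theta$. As a point has zero capacity, the infimum can be taken over $\varphi\in C_c^\infty(0,\theta)$. Set
\[
\psi(r)=\varphi(r)\sqrt{\frac{\sin r}{r}},\qquad g(r)=\frac1{\sin^2r}-\frac1{r^2}=\sum_{n\in\mathbb Z\setminus\{0\}}\frac1{(r-n\pi)^2}.
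\]
The function $g$ is even and convex on $(-\pi,\pi)$, hence increasing on $(0,\pi)$. With $h=\varphi\sqrt{\sin r}=\psi\sqrt r$, integration by parts gives
\[
\int_0^\theta\varphi'^2\sin r\,dr=\int_0^\theta\Big(h'^2-\frac{h^2}4-\frac{h^2}{4\sin^2r}\Big)dr
=\int_0^\theta\psi'^2\,r\,dr-\frac14\int_0^\theta(1+g)\,\psi^2\,r\,dr.
\]
Moreover $\varphi^2\sin r=\psi^2r$, and a disk of radius $\theta$ has first eigenvalue $j^2/\theta^2$. Therefore
\[
\nu\ge\frac{j^2}{\theta^2}-\frac{1+g(\theta)}4=\frac{\Lambda}{4\pi\sin^2(\theta/2)}-\frac{1+g(\theta)+j^2g(\theta/2)}4.
\]
Since $g(1)<0.42$, $g(\frac12)<0.352$ and $j^2<5.79$, the last fraction is smaller than $7/8$.
\end{proof}

The following proposition is our substitute for \eqref{eq:mr}. The value $6$ fixes a convenient scale.

\begin{proposition}\label{prop:lower}
Let $G\subset\R^2$ be a bounded open set with $\la_1(G)\le6$, whose area is bisected by the line $\{y=0\}$. Let $\delta:=6|G|/\Lambda-1$, which is nonnegative by \eqref{eq:fk}. If $\delta<1$, then
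\[
V(G)\ge\Lambda\,\Phi(\delta),\qquad\text{where}\quad\Phi(\delta):=\frac{8(1-\delta)}{63-47\delta}.
\]
\end{proposition}

\begin{proof}
Let $v$ be a first eigenfunction of $G$ with $\int v^2=1$, and put $m=\int v^2\sech^2y\in(0,1)$. We first bound $m$ from below. Let $\chi=\tanh y$, so that $|\nabla\chi|=1-\chi^2=\sech^2y$. Testing the equation of $v$ with $v\chi^2$, we find
\[
\int|\nabla(v\chi)|^2=\la_1(G)\int v^2\chi^2+\int v^2\sech^4y\le6(1-m)+m.
\]
Each of the functions $v\chi_+$ and $v\chi_-$ vanishes outside a set of area $|G|/2$. Applying \eqref{eq:fk} to both and adding, we get
\[
\int|\nabla(v\chi)|^2\ge\frac{2\Lambda}{|G|}\int v^2\chi^2=\frac{12}{1+\delta}\,(1-m).
\]
Hence $6\,\frac{1-\delta}{1+\delta}\,(1-m)\le m$, that is,
\begin{equation}\label{eq:m}
\frac6m\le6+\frac{1+\delta}{1-\delta}=:\nu.
\end{equation}

We now pass from the concentration of $v^2$ to that of $G$. The Mercator map
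\[
\Pi(x,y)=(\sech y\cos x,\ \sech y\sin x,\ \tanh y)
\]
is a covering of the sphere minus its poles, and it pulls the round metric back to $\sech^2y\,(dx^2+dy^2)$. Define $U\ge0$ on $\Sp^2$ by
\[
U(\Pi(x,y))^2=\sum_{n\in\mathbb Z}v(x+2\pi n,y)^2.
\]
Since $G$ is bounded, the sum is locally finite and $U$ vanishes near the poles. Thus $U\in H^1(\Sp^2)$, and $|\nabla(U\circ\Pi)|^2\le\sum_n|\nabla v(x+2\pi n,y)|^2$ by the Cauchy-Schwarz inequality. Using the conformal invariance of the Dirichlet integral, we obtain
\[
\int_{\Sp^2}|\nabla U|^2\le\int|\nabla v|^2\le6,\qquad\int_{\Sp^2}U^2=m,\qquad|\{U\ne0\}|\le|\Pi(G)|\le V(G).
\]
By \eqref{eq:m} and Lemma \ref{le:sphere}, $V(G)\ge\Lambda/(\nu+7/8)=\Lambda\Phi(\delta)$.
\end{proof}

\section{Proof of Theorem \ref{thm:three}}\label{sec:three}
The sets to which Proposition \ref{prop:lower} will be applied are produced by the next lemma. It is the only place in this proof where the third eigenvalue enters.

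\begin{lemma}\label{le:line}
Suppose that $\la_3(\Om)<6$. Then there are a horizontal line $\ell$, bounded open sets $G_1,\dots,G_4$ and pairwise disjoint sets $D_1,\dots,D_4\subset\Om$ such that, for each $i$,
\begin{enumerate}
\item[(i)] $G_i$ is symmetric about $\ell$ and $\la_1(G_i)<6$;
\item[(ii)] $D_i$ is the intersection of $G_i$ with one of the two open half-planes bounded by $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be given by \eqref{eq:space} with $k=3$ and $\la=6$. For $c\in\R$ we split $Q_6=q_c^++q_c^-$, where
\[
q_c^\pm(u)=\int_{\{\pm(y-c)>0\}}\big(|\nabla u|^2-6u^2\big).
\]
Let $I^\pm$ be the set of those $c$ for which $q_c^\pm$ is negative definite on some two-dimensional subspace of $E$. Both sets are open. They are nonempty, because $q_c^+=Q_6$ on $E$ for very negative $c$, and $q_c^-=Q_6$ on $E$ for large $c$.

We claim that $I^+\cup I^-=\R$. If $c$ belonged to neither set, each of $q_c^\pm$ would have at most one negative eigenvalue on $E$, and so would be nonnegative on a two-dimensional subspace. These two subspaces would share a nonzero element $u$, and $Q_6(u)\ge0$, which is impossible. As $\R$ is connected, there is $c\in I^+\cap I^-$. We take $\ell=\{y=c\}$ and translate so that $c=0$.

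Let $\Gamma$ be the unit circle of a two-dimensional subspace on which $q_0^+$ is negative definite. The open sets $\{u\in\Gamma:q_0^+(u_+)<0\}$ and $\{u\in\Gamma:q_0^+(u_-)<0\}$ cover $\Gamma$ and are exchanged by $u\mapsto-u$. By connectedness they have a common element $u$. Put
\[
G_1=\{(x,y):u(x,|y|)>0\},\qquad G_2=\{(x,y):u(x,|y|)<0\},
\]
and $D_i=G_i\cap\{y>0\}$ for $i=1,2$. The sets $D_1,D_2$ are disjoint and lie in $\{u\ne0\}\subset\Om$. The Lipschitz functions $u_+(x,|y|)$ and $u_-(x,|y|)$ belong to $H^1_0(G_1)$ and $H^1_0(G_2)$, respectively, and $Q_6$ is negative on each of them. So (i) holds for $i=1,2$. The same construction with $q_0^-$ gives $G_3,G_4$, with $D_3,D_4$ in the lower half-plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Assume that $|\Om|\la_3(\Om)<77/2$. After a dilation, $|\Om|=77/12$ and $\la_3(\Om)<6$. Lemma \ref{le:line} provides a horizontal line and, once the coordinates are exchanged, a vertical line. We translate $\Om$ so that these lines are the coordinate axes.

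Let $G_i,D_i$ be the sets associated with the horizontal line, and let $\delta_i=6|G_i|/\Lambda-1\ge0$. Since $|G_i|=2|D_i|$ and $\Lambda>18.168$,
\[
\sum_{i=1}^4\delta_i\le\frac{12|\Om|}{\Lambda}-4=\frac{77}\Lambda-4<\frac14.
\]
The function $\Phi(\delta)=\frac8{47}-\frac{128}{47(63-47\delta)}$ is decreasing and concave on $[0,\frac14]$. Bounding it from below by its chord, we find
\[
\sum_{i=1}^4\Phi(\delta_i)\ge3\Phi(0)+\Phi\Big(\frac14\Big)=\frac8{21}+\frac{24}{205}>0.498.
\]
By symmetry $V(D_i)=V(G_i)/2$, so Proposition \ref{prop:lower} yields $V(\Om)\ge\sum_iV(D_i)>0.249\,\Lambda$. The vertical line gives the same bound for $V^\perp(\Om)$. Hence
\begin{equation}\label{eq:big}
V(\Om)+V^\perp(\Om)>0.498\cdot18.168>9.04.
\end{equation}
On the other hand, $|\Om|=4\pi t$ with $t=\frac{77}{48\pi}<0.511$, and $\tan0.511<0.561$. By Lemma \ref{le:upper},
\[
V(\Om)+V^\perp(\Om)\le8\pi\,\frac{0.561}{1.561}<9.033,
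\]
which contradicts \eqref{eq:big}.
\end{proof}

\section{A surgery result for nodal domains}\label{sec:surgery}
In this section we assume that $|\Om|=3\pi$ and write $Q=Q_{j^2}$. With this scale, \eqref{eq:fk} becomes
\begin{equation}\label{eq:heavy}
Q(v)<0\quad\Longrightarrow\quad|\{v\ne0\}|>\pi.
\end{equation}
We fix a finite-dimensional space $E\subset C_c^\infty(\Om)$, a closed disk $B$ containing the supports of all its elements, and a point $p_\infty\notin B$. Note that convergence in $E$ implies uniform convergence. Let $S$ be the $L^2$ unit sphere of $E$, and let
\[
X:=\{u\in S: Q(u_+)<0\text{ and }Q(u_-)<0\}.
\]
This set is open in $S$ and invariant under $u\mapsto-u$. For $u\in X$, both $\{u>0\}$ and $\{u<0\}$ have area larger than $\pi$ by \eqref{eq:heavy}. Consequently
\begin{equation}\label{eq:small}
|\{u>0\}|<2\pi\qquad\text{for all }u\in X.
\end{equation}

\begin{definition}
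For $u\in X$ and $t\ge0$, let $a(u,t):=\frac12\min\{|\{u\ge t\}|,2\pi\}$. A connected component of $\{u>t\}$ is \emph{dominant} if its area is larger than $a(u,t)$.
\end{definition}

By \eqref{eq:small} we have $|\{u>t\}|\le2a(u,t)$, so there is at most one dominant component. When it exists, we denote it by $C(u,t)$.

It does exist for $t=0$. Indeed $a(u,0)=\pi$, and $Q(u_+)<0$ is the sum of $Q(u\mathbf 1_D)$ over the components $D$ of $\{u>0\}$. One of these terms is negative, and the corresponding component has area larger than $\pi$ by \eqref{eq:heavy}. We write
\[
D(u):=C(u,0).
\]

\begin{lemma}\label{le:persist}
Suppose that $C(u,t)$ exists, and let $K\subset C(u,t)$ be compact. Then $C(u',t')$ exists and contains $K$ for all $(u',t')\in X\times[0,\infty)$ close enough to $(u,t)$.
\end{lemma}

\begin{proof}
The function $a$ is upper semicontinuous. At $t=0$ it takes its largest possible value. For $t>0$ and $0<\eps<t$, we have $\{u'\ge t'\}\subset\{u\ge t-\eps\}$ if $(u',t')$ is close to $(u,t)$, and the area of the last set tends to $|\{u\ge t\}|$ as $\eps\to0$.

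A connected open set is exhausted by connected compact subsets. We may thus assume that $K$ is connected and $|K|>a(u,t)$. For $(u',t')$ close to $(u,t)$, we have $u'>t'$ on $K$ and $|K|>a(u',t')$. The component of $\{u'>t'\}$ containing $K$ is then dominant.
\end{proof}

We next define the level at which the superlevel sets of $u$ stop surrounding $D(-u)$. For $u\in X$, choose $p\in D(-u)$ and set
\[
\tau(u):=\inf\Big\{\max_\gamma u_+:\ \gamma\text{ is a path in $\R^2$ from $p$ to $p_\infty$}\Big\}.
\]
This number does not depend on $p$, because $D(-u)$ is path connected and $u_+$ vanishes on it. By Lemma \ref{le:persist}, the same point $p$ can be used for all $u'$ close to $u$, and then $|\tau(u')-\tau(u)|\le\|u'-u\|_\infty$. Hence $\tau$ is continuous on $X$.

Below this level, the isoperimetric inequality improves by a factor of two.

\begin{lemma}\label{le:ring}
Let $u\in X$. For almost every $s\in(0,\tau(u))$ we have $P(\{u>s\})^2\ge8\pi|\{u>s\}|$.
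\end{lemma}

\begin{proof}
By Sard's theorem it suffices to consider a regular value $s$. Then $\{u=s\}$ is a finite union of smooth closed curves, of total length $P(\{u>s\})$. Let $H$ and $H_\infty$ be the components of $\{u<s\}$ containing $D(-u)$ and $\R^2\setminus B$, respectively. They are distinct, since otherwise $p$ and $p_\infty$ could be joined by a path on which $u_+<s<\tau(u)$.

Both $\partial H$ and $\partial H_\infty$ lie in $\{u=s\}$. They are disjoint, because each point of $\{u=s\}$ has a neighborhood whose intersection with $\{u<s\}$ is connected. The sets $H$ and $\R^2\setminus H_\infty$ are bounded and contain $D(-u)$, so each has area larger than $\pi$, and thus perimeter larger than $2\pi$. It follows that $P(\{u>s\})^2\ge16\pi^2$, and we conclude by \eqref{eq:small}.
\end{proof}

The main point of the surgery is that a dominant component survives up to the level $\tau(u)$.

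\begin{proposition}\label{prop:surgery}
If $u\in X$ and $0\le t\le\tau(u)$, then $C(u,t)$ exists.
\end{proposition}

\begin{proof}
We may assume that $t>0$. Then $a:=a(u,t)=\frac12|\{u\ge t\}|$ by \eqref{eq:small}. Suppose that every component $C_i$ of $\{u>t\}$ has area at most $a$. We shall deduce that $Q(u_+)\ge0$, contrary to $u\in X$.

Set $w=\min\{u_+,t\}$ and $f_i=(u-t)\mathbf 1_{C_i}$. Since $w=t$ on each $C_i$,
\begin{equation}\label{eq:split}
Q(u_+)=Q(w)+\sum_iJ(f_i),\qquad\text{where}\quad J(f):=\int|\nabla f|^2-j^2\int(f^2+2tf).
\end{equation}
Let $\widetilde w(z)=w^*(\sqrt2\,z)$. This function has the same Dirichlet integral as $w^*$, and its superlevel sets have half the area of those of $w$. Lemma \ref{le:ring} and \eqref{eq:double} give
\begin{equation}\label{eq:low}
Q(w)\ge2Q(\widetilde w).
\end{equation}
Moreover $|\{\widetilde w>0\}|<\pi$ by \eqref{eq:small}. If $a=0$, there are no components $C_i$, and $Q(u_+)\ge2Q(\widetilde w)\ge0$ by \eqref{eq:heavy}.

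Let now $a>0$. Then $\widetilde w=t$ on the centered disk $\Delta$ of area $a$. Define
\[
e:=\inf\{J(f): f\in H^1_0(\Delta),\ f\ge0\}\le0.
\]
For each such $f$, the function $\widetilde w+f$ vanishes outside a set of area less than $\pi$. Hence $Q(\widetilde w)+J(f)=Q(\widetilde w+f)\ge0$, and so $e$ is finite and
\begin{equation}\label{eq:top}
Q(\widetilde w)+e\ge0.
\end{equation}
Put $\beta_i=|C_i|/a\le1$. The function $z\mapsto f_i^*(\sqrt{\beta_i}\,z)$ is admissible in the definition of $e$. By the P\'olya-Szeg\H{o} inequality,
\[
e\le\int|\nabla f_i|^2-\frac{j^2}{\beta_i}\int(f_i^2+2tf_i)\le\frac{J(f_i)}{\beta_i}.
\]
As $\sum_i\beta_i\le2$ and $e\le0$, we get $\sum_iJ(f_i)\ge2e$. Together with \eqref{eq:split}, \eqref{eq:low} and \eqref{eq:top}, this gives $Q(u_+)\ge2(Q(\widetilde w)+e)\ge0$.
\end{proof}

We call $C(u):=C(u,\tau(u))$ the \emph{core} of $u\in X$. It is a nonempty connected open set.

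\begin{corollary}\label{cor:core}
For every $u\in X$ the following properties hold.
\begin{enumerate}
\item[(i)] $C(u)\subset D(u)$. In particular, $C(u)$ and $C(-u)$ are disjoint.
\item[(ii)] Each compact subset of $C(u)$ is contained in $C(u')$ for all $u'\in X$ close enough to $u$.
\item[(iii)] Every loop in $C(u)$ has winding number zero around every point of $C(-u)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $t\in[0,\tau(u)]$, consider the component of $\{u>0\}$ which contains $C(u,t)$. By Lemma \ref{le:persist} it is locally constant in $t$, and for $t=0$ it is $D(u)$. This proves (i). Property (ii) follows from the same lemma and the continuity of $\tau$.

Let $\sigma$ be a loop in $C(u)$ and let $p\in C(-u)$. By (i), $p\in D(-u)$. Since $\min_\sigma u>\tau(u)$, there is a path from $p$ to $p_\infty$ on which $u_+<\min_\sigma u$. This path does not meet $\sigma$, so $\sigma$ has the same winding number around $p$ and around $p_\infty$. The latter is zero because $\sigma\subset B$.
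\end{proof}

\section{Proof of Theorems \ref{thm:four} and \ref{thm:main}}\label{sec:four}
We first use the cores to define a direction, and then show that such a direction cannot exist if $E$ is a four-dimensional space on which $Q$ is negative definite.

\subsection{The direction between the two cores}

\begin{proposition}\label{prop:odd}
In the setting of Section \ref{sec:surgery}, there is a continuous map $\Theta\colon X\to\Sp^1\subset\mathbb C$ such that $\Theta(-u)=-\Theta(u)$.
\end{proposition}

\begin{proof}
We identify $\R^2$ with $\mathbb C$ and put $M(u)=C(u)\times C(-u)$. On this connected open set the function $(p,q)\mapsto p-q$ does not vanish. The fundamental group of $M(u)$ is generated by loops in which one of the two points is fixed. By Corollary \ref{cor:core}(iii), applied to $u$ and to $-u$, the function $p-q$ has winding number zero along these loops. It therefore has a continuous argument $\theta_u\colon M(u)\to\R$, which is unique up to an additive constant in $2\pi\mathbb Z$.

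By Corollary \ref{cor:core}(ii), the sets $\{u\in X:(p,q)\in M(u)\}$, with $(p,q)\in\mathbb C^2$, form an open cover of $X$. Hence there are a locally finite continuous partition of unity $(\rho_n)$ on $X$ and pairs $(p_n,q_n)$ such that $(p_n,q_n)\in M(u)$ whenever $u\in\operatorname{supp}\rho_n$. Note that $(q_n,p_n)\in M(u)$ whenever $-u\in\operatorname{supp}\rho_n$. We define
\[
\Theta(u):=\exp\Big(\frac i2\sum_n\rho_n(u)\,\theta_u(p_n,q_n)+\frac i2\sum_n\rho_n(-u)\,\theta_u(q_n,p_n)\Big),
\]
omitting the terms with zero coefficient. The weights $\rho_n(u)/2$ and $\rho_n(-u)/2$ add up to one, so $\Theta(u)$ does not depend on the choice of $\theta_u$. Taking $\theta_{-u}(p,q)=\theta_u(q,p)+\pi$, we see that $\Theta(-u)=-\Theta(u)$.

It remains to check continuity at a given $u_0\in X$. Near $u_0$ only finitely many pairs occur in the two sums, and all of them belong to $M(u_0)$. Let $K\subset M(u_0)$ be a connected compact set containing them. By Corollary \ref{cor:core}(ii), $K\subset M(u)$ for $u$ close to $u_0$. As $K$ is connected, we can choose $\theta_u$ equal to $\theta_{u_0}$ on $K$. Then only the weights depend on $u$, and they are continuous.
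\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Assume that $|\Om|\la_4(\Om)<3\Lambda$. After a dilation, $|\Om|=3\pi$ and $\la_4(\Om)<j^2$. Let $E$ be the four-dimensional space given by \eqref{eq:space}, so that $S$ is a three-dimensional sphere on which $Q<0$. The function
\[
\zeta(u):=\big(\min\{-Q(u_+),-Q(u_-)\}\big)_+
\]
is even and continuous on $S$, and it is positive exactly on $X$. With $\Theta$ as in Proposition \ref{prop:odd}, set
\[
\mathcal T(u):=\big(Q(u_+)-Q(u_-),\ \zeta(u)\Theta(u)\big)\in\R\times\mathbb C,
\]
where the second entry is zero outside $X$. This is a continuous odd map from $S$ to $\R^3$. By the Borsuk-Ulam theorem it vanishes at some $u\in S$. From the first entry, $Q(u_+)=Q(u_-)=Q(u)/2<0$. Then $u\in X$, and the second entry has modulus $\zeta(u)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
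For $k=1,2$ we use \eqref{eq:classical} and $\Lambda>4\pi$. For $k=3$ we use Theorem \ref{thm:three} and $77/2>12\pi$. For $k=4$ we use Theorem \ref{thm:four} and $3j^2>16$.
\end{proof}

\end{document}
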